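\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
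\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Hypercubic representations and the Mumford--Tate conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an abelian variety over a number field. We prove that, on each irreducible constituent of the Tate module, every simple factor of type $B$ of the $\ell$-adic monodromy group, of any rank, is a factor of the Mumford--Tate group. Hence the Mumford--Tate conjecture holds whenever the constituents are rectangular for one prime $\ell$. As an application, we show that the root system of the monodromy group of any abelian variety is the same at all primes, up to exchanging types $C_n$ and $D_n$.
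\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Monodromy groups of abelian varieties}
\subsubsection{}
Let $A$ be an abelian variety of dimension $g$ over a number field $K\subset\overline\Q\subset\C$, with Mumford--Tate group $\bM$. For a prime $\ell$, let $\bG_\ell$ be the identity component of the Zariski closure of the image of $\rho_\ell:\Gal_K\to\GL(V_\ell A)$. Fix isomorphisms $\overline\Q_\ell\simeq\C$. The complexified Lie algebras $\fg_\ell$ and $\fm$ of these groups then act on $V:=H_1(A(\C),\C)$. There are two basic questions about the compatible system $\{\rho_\ell\}$.

\medskip
\noindent\textbf{Q1}. (Mumford--Tate conjecture) Is $\bG_\ell=\bM_{\Q_\ell}$?

\medskip
\noindent\textbf{Q2}. ($\ell$-independence) Is the conjugacy class of $\bG_{\ell,\C}$ in $\GL(V)$ the same for all $\ell$?

\medskip
The second question is \cite[Q3(i)]{HL25} for the identity components, in the case of abelian varieties. The following facts are known. Throughout, type $B$ includes $B_1=A_1$ and $B_2=C_2$.
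\begin{enumerate}[(A)]
\item One has $\bG_\ell\subset\bM_{\Q_\ell}$ \cite{Del82}. Equality for one $\ell$ implies equality for all $\ell$ \cite[Theorem 4.3]{LP95}.
\item The group $\bG_\ell$ is reductive, and $\fg_\ell$ and $\fm$ have the same commutant $\End(A_{\overline\Q})\otimes\C$ \cite{Fal83}. So they have the same submodules in $V$; we call the irreducible ones the \emph{constituents}. The Galois image contains an open subgroup of $\bG_\ell(\Q_\ell)$ \cite{Bog80}.
\item The simple factors of $\fg_\ell$ are classical, and the constituents have minuscule highest weights \cite[Corollary 5.11]{Pin98}.
\item The answer to Q1 is yes if all simple factors of $\fm$ are of type $B$ \cite[Theorem 1.3.4, Example 1.3.5(iv)]{Vas08}.
\end{enumerate}

The usual approach to both questions is to recover a group from its weights and its commutant. This fails for spin representations. By (C), a factor of type $B$ acts through its spin representation, whose weights are the vertices of a cube. By the classification of Hui and Lee \cite[Theorem 1.1]{HL25}, a constituent is \emph{rectangular} exactly when all simple factors acting on it are of type $B$, and it is then hypercubic of length $2$. The cube does not distinguish $B_{a+b}$ from $B_a\times B_b$ \cite[Theorem 4]{LP90}. This is one of the two ambiguities that confine Pink's result on Q2 \cite[Theorem 5.13]{Pin98} to a set of primes of density one; see \cite{Jia25} for the same ambiguities in positive characteristic.

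For Q1, the difficulty is that the hypothesis in (D) concerns $\bM$. None of the facts above prevents $\bG_\ell$ from being a spin group while $\bM=\GSp_{2g}$. The smallest instance is $A_1^3$ with $g=4$ \cite{Mum69,Noo00}. In higher rank one meets $B_5$ with $g=16$, then $B_2^3$ and $B_6$ with $g=32$, and so on.

\subsubsection{}
We remove this obstruction in every rank.

\begin{thm}\label{main}
Let $A$ be an abelian variety over a number field and $\ell$ a prime. Let $V'\subset V$ be a constituent, and $\fg_\ell'\subset\fm'$ the images of $\fg_\ell\subset\fm$ in $\End(V')$. Then every simple ideal of type $B$ of $\fg'_\ell$ is an ideal of $\fm'$.
\end{thm}

\begin{thm}\label{MT}
Suppose that for one prime $\ell$ every constituent is a rectangular representation of $\bG_{\ell,\C}$, that is, all simple factors of $\fg_\ell$ are of type $B$. Then the Mumford--Tate conjecture holds for $A$ at all primes.
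\end{thm}

\begin{remark}
There is no hypothesis on $K$, on the endomorphisms of $A$, or on its reduction. If $\bM$ has no factor of Shimura type $D_4^{\mathbb H}$, then Theorem \ref{main} and \cite[Theorem 1.3.6]{Vas08} show that every simple ideal of type $B$ of $\fg_\ell$ is an ideal of $\fm$ itself.
\end{remark}

\subsection{Application to $\ell$-independence}
Call a simple factor of $\fg_\ell$ \emph{ambiguous} if it has type $C_n$ or $D_n$ with $n\geq3$, and $V$ is a sum of trivial representations and copies of one irreducible $2n$-dimensional representation of it.

\begin{thm}\label{indep}
Let $A$ be an abelian variety over a number field and $\ell,\ell'$ any two primes. After conjugation by an element of $\bM(\C)$, the following assertions hold.
\begin{enumerate}[(i)]
\item The groups $\bG_{\ell,\C}$ and $\bG_{\ell',\C}$ have a common maximal torus.
\item Their root systems coincide, except that a factor $C_n$ ($n\geq3$) of one may be replaced by its subsystem $D_n$ in the other.
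\end{enumerate}
In particular, the answer to Q2 is yes if $\fg_\ell$ has no ambiguous factor for one $\ell$.
\end{thm}

\begin{cor}\label{EndZ}
Suppose that $\End(A_{\overline\Q})=\Z$, and that $2g$ is not of the form $(2n)^k$ with $n\geq3$ and $k\geq3$ odd.
\begin{enumerate}[(i)]
\item The conjugacy class of $\bG_{\ell,\C}$ in $\GL(V)$ is the same for all primes $\ell$.
\item If moreover $2g$ is neither $2^{4j+1}$ with $j\geq1$, nor $\binom{2j}{j}$ with $j\geq3$ odd, then the Mumford--Tate conjecture holds for $A$.
\end{enumerate}
\end{cor}

\begin{remark}
Part (i) applies to every $g<108$. Part (ii) adds infinitely many dimensions to \cite[Theorem 5.14]{Pin98}, for example $g=32,64,512,1024$. We do not settle Q1 or Q2 in general. Our method needs an orthogonal representation of odd dimension, and it does not separate $C_n$ from $D_n$.
\end{remark}

\subsection{Organization of the article}
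Section 2 contains four elementary results on representations, quadratic lattices and power series. Section 3 proves Theorem \ref{main} for odd $\ell$. Section 4 treats $\ell=2$ and deduces the other results. The strategy of Section 3 is as follows.

A factor of type $B$ gives a Galois stable quadratic space $W\subset\End(V)$ of odd dimension. A general Frobenius element fixes a line in $W$, and this line is spanned by an endomorphism of the reduction of $A$. We add a definite space of large dimension $m$ to $W$, and let the spin group of the sum act on the Tate module of a power $B$ of $A$. Then $\Spin_m$ acts on $B$ by quasi-isogenies, while the larger group $\Spin_{m+1}$ acts on its reduction. This produces Galois stable sets of Hecke translates of $B$ with very many congruences among them. There are two further steps.
\begin{itemize}
\item The congruences force a polynomial that vanishes on one of these sets to vanish on most points of all later ones. So the sets concentrate on a subvariety $Z$ whose dimension is polynomial in $m$ (Proposition \ref{small}).
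\item The monodromy of $Z$ contains the large spin group (Proposition \ref{mono}) and is normalized by $\bM$. Since $Z$ is small, this forces $\bM$ to preserve $W$ on each constituent.
\end{itemize}
Enlarging a quadratic space is a familiar device for Kuga--Satake varieties \cite{MP16}. The extrapolation follows the pattern of Schneider's method in its $p$-adic form \cite{Ser66}, and our use of mixing follows \cite{EM93}. The second step relies on the Andr\'e--Pink--Zannier conjecture, proved by Richard and Yafaev \cite{RY}.

\section{Spin representations and local lemmas}

\subsection{Short roots}
All roots of a simply laced factor are regarded as short.

\begin{lemma}\label{edges}
Consider a faithful irreducible minuscule representation of a complex reductive Lie algebra with classical simple factors. The short roots are exactly the edge vectors of the convex hull of the weights.
\end{lemma}

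\begin{proof}
The convex hull is the product of those of the simple factors. For a simple factor it is a hypersimplex ($A_n$), a cube ($B_n$), a cross-polytope ($C_n$, $D_n$) or a half-cube ($D_n$). In the usual coordinates the edge vectors are $\epsilon_i-\epsilon_j$ in the first case, $\pm\epsilon_i$ in the second, and $\pm\epsilon_i\pm\epsilon_j$ in the last two.
\end{proof}

\subsection{Small Lie algebras containing a spin algebra}
Let $\cW$ be a complex quadratic space of odd dimension $N$. Let $\omega$ be the product of the vectors of an orthonormal basis, scaled so that $\omega^2=1$. The even Clifford algebra $\Cl^+\simeq\Cl(\cW)/(\omega-1)$ is a matrix algebra, and the monomials $g_I$ with $|I|\leq(N-1)/2$ form a basis of it. Let $\Lambda^k$ be the span of those with $|I|=k$. Then $\fb:=\Lambda^2$ is $\mathfrak{so}(\cW)$. The $\Lambda^k$ are pairwise non-isomorphic irreducible $\fb$-modules, and are mutually orthogonal for the trace form.

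Let $\V=\V_0\oplus\V_1$, where $\V_0\neq0$ is a $\Cl^+$-module and $\fb$ acts by zero on $\V_1$. Write $\End(\V_0)=\Cl^+\otimes\cD$, where $\cD$ is the commutant.

\begin{prop}\label{overalg}
Let $N$ be sufficiently large. Let $\fh\subset\End(\V)$ be a semisimple Lie algebra containing $\fb$, whose simple ideals have dimension at most $N^9$. There is a commutative subalgebra $\cB\subset\cD$ such that the following assertions hold for every $X\in\End(\V_0)\times\End(\V_1)$ normalizing $\fh$.
\begin{enumerate}[(i)]
\item $X|_{\V_0}\in\cD\oplus(\Lambda^1\otimes\cD)\oplus(\Lambda^2\otimes\cB)$.
\item If $X|_{\V_0}\in\cD$, then it commutes with $\cB$.
\end{enumerate}
\end{prop}

\begin{proof}
Every irreducible $\fb$-submodule of $\fh$ embeds in a simple ideal, so has dimension at most $N^9$. The off-diagonal blocks of $\End(\V)$ are sums of spin representations, of dimension $2^{(N-1)/2}>N^9$. Hence $\fh$ preserves $\V_0$ and $\V_1$. Its image in $\End(\V_0)$ is a semisimple Lie algebra
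$$\fh'=\bigoplus_k\Lambda^k\otimes\fh_k,\qquad\fh_k\subset\cD,$$
with $1\in\fh_2$, and $\fh_k=0$ for $k\geq10$. The trace form is non-degenerate on $\fh'$, hence on each $\fh_k$.

Let $k\geq2$ be maximal with $\fh_k\neq0$, and choose $Y,Y'\in\fh_k$ with $\mathrm{tr}(YY')\neq0$. Choose $I,J$ of size $k$, disjoint if $k$ is odd and with one common element if $k$ is even. Then $g_I$ and $g_J$ anticommute, so
$$[g_I\otimes Y,\;g_J\otimes Y']=g_Ig_J\otimes(YY'+Y'Y)\neq0 .$$
This element has degree at least $2k-2$. Therefore $k=2$.

The same formula shows that $\cB:=\fh_2$ is closed under anticommutators. Taking disjoint $I,J$ of size $2$ gives $[\cB,\cB]\subset\fh_4=0$. So $\cB$ is a commutative algebra. It is reduced, because its trace form is non-degenerate.

Now $X|_{\V_0}$ induces a derivation of $\fh'$, which is inner. So it differs from an element of $\fh'$ by an element commuting with $\fb$, that is, by an element of $\cD$. This gives (i). In (ii), $X$ induces a derivation of $\cB\simeq\C\times\dots\times\C$, and this derivation is zero.
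\end{proof}

\subsection{Witt's theorem with congruences}

\begin{lemma}\label{witt}
Let $O$ be a complete discrete valuation ring of odd residue characteristic, with uniformizer $\varpi$, and $L$ a unimodular quadratic $O$-lattice. Let $\xi_1,\dots,\xi_d\in L$ be linearly independent modulo $\varpi$. Suppose that $\xi_i'\equiv\xi_i\pmod{\varpi^t}$ for some $t\geq1$, and that the two families have the same Gram matrix. Then $k\xi_i=\xi'_i$ for all $i$, for some $k\in\SO(L)$ with $k\equiv1\pmod{\varpi^t}$.
\end{lemma}

\begin{proof}
Write $\xi_i'=\xi_i+\varpi^t\delta_i$. Then $(\xi_i,\delta_j)+(\delta_i,\xi_j)\equiv0\pmod\varpi$. So there is a skew endomorphism $X$ of $L$ with $X\xi_i\equiv\delta_i\pmod\varpi$. The isometry $(1+\varpi^tX/2)(1-\varpi^tX/2)^{-1}$ takes $\xi_i$ to $\xi'_i$ modulo $\varpi^{t+1}$. Repeat and pass to the limit.
\end{proof}

\subsection{Zeros of $p$-adic power series}
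The next lemma is a form of a bound of Oesterl\'e \cite{Oes82}. We normalize $|p|=p^{-1}$.

\begin{lemma}\label{zeros}
Let $f=\sum_bc_bx^b$ be a power series in $D$ variables over a complete extension of $\Q_p$, with $|c_b|\leq p^{-|b|}$. Let $T>0$ and $j\geq0$. Either $|f|\leq p^{-T}$ on $\Z_p^D$, or the zeros of $f$ in $\Z_p^D$ meet at most $Tp^{j(D-1)}$ residue classes modulo $p^j$.
\end{lemma}

\begin{proof}
For a non-zero series whose coefficients tend to $0$, let $\delta(f)$ be the degree of its reduction $\bar f$, after scaling so that the largest coefficient is a unit. If the first alternative fails, then $\delta(f)<T$. We show by induction on $j$ that the zeros of any such series meet at most $\delta(f)p^{j(D-1)}$ classes.

For $j=0$, note that $f$ has no zero if $\delta(f)=0$. For $a\in\{0,\dots,p-1\}^D$, let $m_a$ be the multiplicity of $\bar f$ at $a$. The Taylor coefficients of the scaled series at $a$ are integral, and one of degree $m_a$ is a unit. Hence $\delta(f(a+px))\leq m_a$. The Schwartz--Zippel lemma with multiplicities \cite{DKSS13} gives $\sum_am_a\leq\delta(f)p^{D-1}$, which completes the induction.
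\end{proof}

\section{Congruences between Hecke translates}

\subsection{Notation and terminology}
In this section $\ell$ is odd. We enlarge $K$ freely, and assume that $\rho_\ell(\Gal_K)\subset\bG_\ell(\Q_\ell)$ and that all endomorphisms of $A$ are defined over $K$.
\begin{itemize}
\item $\fs$: a simple ideal of $\fg_\ell$, isomorphic to $\mathfrak{so}_d$ with $d\geq3$ odd.
\item $\dagger$: the adjoint for a fixed polarization.
\item $A_v$: the reduction of $A$ over $\overline\F_p$ at a place $v\mid p$ of $\overline\Q$ of good reduction. Its prime-to-$p$ Tate modules are identified with those of $A$.
\item $\|P(y)\|_v:=|P(y)|_v/\max_j|y_j|_v^k$, for a form $P$ of degree $k$ and a point $y$ of projective space.
\end{itemize}

\subsection{Axes of Frobenius elements}
Let $\eps$ be the projector of $V$ onto $\fs V$ along $V^{\fs}$. Then $\eps^\dagger=\eps$, and $\eps\in\End(A)\otimes\C$ by (B). By (C) we have $\eps V=S\otimes E$, where $S$ is the spin representation of $\fs$.

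The algebra $\End(S)$ contains a unique copy $W$ of the standard representation of $\fs$. We view $W$ in $\End(V)$, acting by zero on $V^\fs$. It is stable under $\bG_\ell$ and under $\dagger$, and $\dagger$ acts on it by a sign $\eta$. Define a non-degenerate quadratic form $Q$ on $W$ by
$$w^2=\eta\,Q(w)\,\eps .$$

\begin{lemma}\label{axes}
There exist an orthonormal basis $e_1,\dots,e_d$ of $W$, a totally real number field $R\subset\C$, places $v_1,\dots,v_d$ of $\overline\Q$ of good reduction not above $\ell$, and elements $w_i\in\End(A_{v_i})\otimes R$, such that $w_i$ acts on $V$ as a unit vector of $W$ and
$$w_i-e_i\in\ell^3\textstyle\sum_j\overline\Z_\ell\,e_j .$$
Moreover $\eps\in\End(A)\otimes R$.
\end{lemma}

\begin{proof}
Call an element of $\bG_\ell$ \emph{separating} if it has as many distinct eigenvalues on $V$ as a maximal torus has distinct weights. This is a non-empty Zariski open condition.

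Let $\pi$ be a separating Frobenius element at a place $v\nmid\ell$ of good reduction. It is semisimple, so its eigenspaces are the weight spaces of a maximal torus. The non-zero weights of $W$ are differences of weights of $V$. Hence $\pi$ fixes exactly one line in $W$, and this line is spanned by a unit vector $w$.

The weights of $S$ have multiplicity one. So $w$ acts on each eigenspace of $\pi$ by a scalar in $\{0,\pm\sqrt\eta\}$, and $w\in\Q[\pi]\otimes\overline\Q$. Write $w=\sum_\chi c_\chi p_\chi$, where the $p_\chi$ are the idempotents attached to the characters $\chi$ of $\Q[\pi]$. The algebra $\Q[\pi]$ is a product of CM and totally real fields, on which $\dagger$ is complex conjugation. Thus $w^\dagger=\eta w$ gives $c_{\bar\chi}=\eta c_\chi$. Every complex conjugation in $\Gal_\Q$ sends $p_\chi$ to $p_{\bar\chi}$ and $c_\chi$ to $\eta c_\chi$, so it fixes $w$. Therefore $w$, and with it $\eps=\eta w^2$, is defined over a totally real field.

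Let $F_0/\Q_\ell$ be the field of definition of $\fs$, and $W_0$ the $F_0$-form of $W$. The map $\bG_\ell\to\Res_{F_0/\Q_\ell}\SO(W_0)$ is surjective. By (B), the Galois image in $\SO(W_0)(F_0)$ is open. Choose an orthogonal basis of $W_0$ and rescale it to obtain $e_1,\dots,e_d$. For each $i$, the open image contains an element whose fixed space is the line of $e_i$. By Chebotarev's theorem we may approximate it by separating Frobenius elements. Their fixed lines tend to the line of $e_i$, and the lemma follows.
\end{proof}

Let $\lambda$ be the place of $R$ induced by $R\subset\C\simeq\overline\Q_\ell$. Every finite extension of $\Q_\ell$ lies in a completion of a totally real field. So we may enlarge $R$ until $F:=R_\lambda$ contains $\sqrt{-1}$ and the $e_i$ are defined over $F$. Let $O$ be the ring of integers of $F$, $\varpi$ a uniformizer, and $q:=|O/\varpi|$. Let $\A$ be the ring of finite adeles of $R$.

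\subsection{An auxiliary abelian variety}
\subsubsection{}
Put $r:=2d+2$, and let $m\geq d(2r-1)$ be even. The field $R$ does not depend on $m$. Implied constants may depend on $m$ and on all data fixed before Proposition \ref{measures}, but not on the parameters $n$, $n_0$, $\bn$ below.

Let $\cC$ be the ring generated by anticommuting elements $u_0,\dots,u_m$ with $u_0^2=\eta$ and $u_j^2=1$ for $j\geq1$. Declare its monomials orthonormal, and let it act on itself from the left. Then $u_0$ has transpose $\eta u_0$, and the other $u_j$ are symmetric. Put
$$B:=A\otimes_\Z O_R\otimes_\Z\cC .$$
We polarize $B$ using the polarization of $A$, the trace form of $O_R$, and this inner product. Put
$$\tilde w:=w\otimes u_0\quad(w\in W),\qquad f_j:=\eps\otimes u_j\quad(1\leq j\leq m).$$
The endomorphisms $\tilde e_1,\dots,\tilde e_d,f_1,\dots,f_m$ of $V_\ell A\otimes F\otimes\cC$ are $\dagger$-symmetric, anticommute, and have square $\eps$. They form an orthonormal basis of a quadratic space $\cW$ over $F$. Let $L$ be their $O$-span.

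The group $\cG:=\Spin(\cW)(F)$ acts symplectically on $V_\ell B$. It acts through the Clifford algebra on the image of $\eps$ in the $\lambda$-component, and trivially on the complement. In the same way, the $R$-group
$$H:=\Spin(Rf_1\oplus\dots\oplus Rf_m)$$
acts on $B$ by quasi-isogenies that preserve the polarization and are defined over $K$.

Since $\ell$ is odd, the first congruence subgroup of $\SO(L)$ lifts uniquely to a pro-$\ell$ subgroup $\cK\subset\cG$. Let $\cK_W\subset\cK$ consist of the elements that fix all $f_j$ and are trivial on $L/\varpi^3L$. After enlarging $K$, each $\sigma\in\Gal_K$ acts on $\cW$ as an element $\sigma_1\in\cK_W$. Then
\begin{equation}\label{galconj}
\sigma\gamma\sigma^{-1}=\sigma_1\gamma\sigma_1^{-1}\qquad(\gamma\in\cG).
\end{equation}
So the lattice spanned by $\cK\cdot T_\ell B$ is Galois stable. Replacing $B$ by an isogenous variety, and scaling the polarization, we may assume that $\cK$ preserves $T_\ell B$.

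Choose $N_0\geq3$ prime to $\ell$ and to the $v_i$, and a full level $N_0$ structure on $B$. We may assume that it is defined over $K$. Let $\cA$ be the quasi-projective moduli scheme over $\Z[1/N_0]$ on which $B$ defines a point, and fix a projective embedding of $\cA$. A symplectic automorphism $\gamma$ of the adelic Tate module of $B$ moves the integral lattice and the level structure. We denote the resulting \emph{Hecke translate} of $B$ by $[\gamma]\in\cA(\overline\Q)$.

\subsubsection{}
For $1\leq i\leq d$, let $\cW_i$ be spanned by $\tilde e_i$ and $2r-1$ of the $f_j$, using disjoint sets of $f_j$ for different $i$. As $\sqrt{-1}\in O$, the lattice $L\cap\cW_i$ is an orthogonal sum of hyperbolic planes, with isotropic bases $x_{is}^+,x_{is}^-$ ($1\leq s\leq r$) and $\tilde e_i=x^+_{i1}+x^-_{i1}$. Choose $a_i\in\Spin(\cW_i)(F)$ with
$$a_i\,x_{is}^\pm=\varpi^{\pm2}x_{is}^\pm .$$
The $a_i$ commute. For $\bn\in\Z_{\geq0}^d$, put $a^\bn:=\prod_ia_i^{n_i}$. The vectors $\varpi^{2n_i}a^{-\bn}\tilde e_i=x_{i1}^++\varpi^{4n_i}x_{i1}^-$ lie in $L$ and are independent modulo $\varpi$. The stabilizer in $\cG$ of all the $\tilde e_i$ is $H(F)$. So Lemma \ref{witt} gives, for $\gamma\in\cG$,
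\begin{equation}\label{frame}
\varpi^{2n_i}(\gamma^{-1}-a^{-\bn})\tilde e_i\in\varpi L\ \text{ for all }i\quad\Longrightarrow\quad\gamma\in H(F)\,a^\bn\,\cK .
\end{equation}

Let $\nu$ be the invariant probability measure on the compact space $H(R)\backslash H(\A)$. Let $\mu_\bn$ be its image under $h\mapsto[ha^\bn]$, a finitely supported measure on $\cA(\overline\Q)$. We say that $\bn$ has \emph{level $n$} if its entries lie in $\{n,n+1\}$, and we write $\mu_n:=\mu_{(n,\dots,n)}$.

\begin{prop}\label{measures}
Let $\bn$ have level $n\geq1$.
\begin{enumerate}[(i)]
\item The measure $\mu_\bn$ is $\Gal_K$-invariant. It does not change if the $\tilde e_i$, $\cW_i$, $a_i$ are transported by an element of $\cK_W$.
\item Its support has $\ll q^{2m^2n}$ points, each of logarithmic Weil height $\ll n$.
\end{enumerate}
\end{prop}

\begin{proof}
(i). Let $\sigma_1\in\cK_W$. Since $2n_i+3\geq2n_j+1$, we have
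$$\varpi^{2n_i}(\sigma_1^{-1}-1)\tilde e_i\in\varpi\textstyle\sum_jO\,\varpi^{2n_j}\tilde e_j .$$
Applying $a^{-\bn}$ and \eqref{frame}, we get $\sigma_1a^\bn\in H(F)a^\bn\cK$. By \eqref{galconj}, an element $\sigma\in\Gal_K$ sends $[ha^\bn]$ to $[h\sigma_1a^\bn]$. Both assertions now follow from the right invariance of $\nu$.

(ii). We may take $h$ in a fixed compact set. The point $[ha^\bn]$ is unchanged under right multiplication of $h$ by a fixed open subgroup away from $\lambda$, and by the congruence subgroup of level $\varpi^{4n+5}$ in $H(F)\cap\cK$. This gives the count, since $\dim H\leq m^2/2$.

Each point is isogenous to $B$ by an isogeny of degree $e^{O(n)}$, so its stable Faltings height $h_{\mathrm{Fal}}$ is $O(n)$. A Weil height on $\cA$ is $\ll1+\max(0,h_{\mathrm{Fal}})$ \cite{Fal83}.
\end{proof}

\subsection{Lifts of the reduction}\label{s:lifts}
Fix $i$, and let $v:=v_i$ have residue characteristic $p$. By Lemma \ref{witt}, some element of $\cK_W$ takes $\tilde e_i$ to $\tilde w_i$. So Proposition \ref{measures}(i) allows us to assume $e_i=w_i$ while working with this $i$. The $R$-group
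$$H_i:=\Spin(R\tilde w_i\oplus Rf_1\oplus\dots\oplus Rf_m)$$
acts on $B_v$ by quasi-isogenies preserving the polarization. It contains $H$, and $a_i\in H_i(F)\subset\cG$. Put
$$X:=H_i(R)\backslash H_i(\A),\qquad D:=[R:\Q]\dim H_i\leq[R:\Q]\,m^2 .$$

Let $\breve O$ be the ring of integers of the completed maximal unramified extension of $K_v$. Let $\breve O[[t]]$, with $t=(t_1,t_2,\dots)$, be the universal deformation ring of $B_v[p^\infty]$. We choose the coordinates so that the point $z$ given by $B[p^\infty]$ is $t=0$. The automorphism group of $B_v[p^\infty]$ acts on this ring, and an open subgroup acts trivially on any given Artinian quotient, by rigidity \cite[\S1]{Kat81}.

Choose a uniform pro-$p$ open subgroup $J\subset H_i(R\otimes\Q_p)$ so small that:
\begin{itemize}
\item $J$ acts by automorphisms of $B_v[p^\infty]$, and trivially on $\breve O[[t]]/(p,t)^3$;
\item $J\cap H(R\otimes\Q_p)$ acts by automorphisms of $B[p^\infty]$, and so fixes $z$.
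\end{itemize}
Let $J_j$ be the normal subgroup of $p^j$-th powers in $J$. An ordered basis $\kappa_1,\dots,\kappa_D$ of $J$ gives a bijection $\Z_p^D\to J$, $s\mapsto\kappa_1^{s_1}\cdots\kappa_D^{s_D}$. It matches the classes modulo $p^j$ with the cosets of $J_j$ \cite[Chapter 4]{DDMS99}.

Let $U'$ be a compact open subgroup of $H_i$ over the adeles away from $\lambda$ and $p$, which preserves the Tate lattice and the level structure of $B$. We may assume that $U'$ and $J$ preserve the standard lattice of the quadratic space. Given $\bn$ of level $n$ with $n_i=n$, put
$$a':=\prod_{j\neq i}a_j^{n_j},\qquad\cK':=H_i(F)\cap a'\cK a'^{-1},\qquad U_j:=\cK'\times U'\times J_j .$$

By weak approximation, $X=(H_i(R)\cap J)\backslash(J\times H_i(\A^p))$. For $x=(x_p,x^p)$ in this product, take the prime-to-$p$ Hecke translate of $B_v$ by $x^pa'$. Its $p$-divisible group is $B_v[p^\infty]$. Lift it, by the Serre--Tate theorem, according to the deformation $x_pz$. The polarization lifts because $x_p$ preserves it.

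An element $\gamma\in H_i(R)\cap J$ gives an isomorphism between the special fibres attached to $x$ and $\gamma x$, and it carries $x_pz$ to $\gamma x_pz$. We thus obtain a map
$$y:X\longrightarrow\cA(\breve O).$$
It is right invariant under $\cK'\times U'$, and the reduction of $y(x)$ depends only on $xU_0$. Each class in $H(R)\backslash H(\A)$ has a representative with $h_p\in J$, and then $h_pz=z$. Hence
\begin{equation}\label{algpts}
y(ha_i^t)=[ha_i^ta']\qquad(h\in H(\A),\ t\geq0).
\end{equation}

\begin{lemma}\label{schwarz}
Let $P$ be a form with integer coefficients, $x\in X$, and $T>0$. Either $\|P(y(\cdot))\|_v\leq p^{-T}$ on all of $xU_0$, or the zeros of $\kappa\mapsto P(y(x\kappa))$ meet a proportion at most $Tp^{-j}$ of the cosets of $J_j$ in $J$.
\end{lemma}

\begin{proof}
Divide $P$ by a power of a coordinate that does not vanish at the reduction of $y(x)$. This gives an element of the completed local ring of $\cA$, which is a quotient of $\breve O[[t]]$. Lifting it and composing with $x_p$, we get $\varphi\in\breve O[[t]]$ with $\|P(y(x\kappa))\|_v=|\varphi(\kappa z)|$ for all $\kappa\in J$.

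The group $J$ acts on the ring $\breve O\langle t/p\rangle$ of restricted power series, and trivially modulo $p^2$. As in \cite{Poo14}, expand $\kappa_l^{s_l}=\sum_b\binom{s_l}{b}(\kappa_l-1)^b$. We obtain
$$\varphi(\kappa_1^{s_1}\cdots\kappa_D^{s_D}z)=\sum_{b}c'_b\binom{s_1}{b_1}\cdots\binom{s_D}{b_D},\qquad|c'_b|\leq p^{-2|b|}.$$
Since $|1/b!|\leq p^{b}$ for every integer $b\geq0$, this is a power series to which Lemma \ref{zeros} applies.
\end{proof}

\subsection{Equidistribution}
Keep the notation of \S\ref{s:lifts}. Put $T=T(n):=q^{n/D}$, and let $j=j(n)$ be the largest integer with $p^j\leq T^2$. Let $\vol$ be the invariant probability measure on $X$, and $\nu_t$ the image of $\nu$ under $h\mapsto ha_i^t$.

\begin{prop}\label{equi}
For every $U_j$-invariant subset $\cE\subset X$ and $t\in\{n,n+1\}$,
$$|\nu_t(\cE)-\vol(\cE)|\ll q^{-n}.$$
\end{prop}

\begin{proof}
Let $\phi$ be the density of the average of the right translates of $\nu$ by $U_j$.

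\emph{Step 1: $\nu_t(\cE)=\int_X\phi(x)1_\cE(xa_i^t)\,dx$.}
Let $\kappa\in\cK'$ and $\gamma:=\kappa a_i^ta'$. For $l\neq i$ we have $\gamma^{-1}\tilde e_l=(a_i^ta')^{-1}\tilde e_l$. Also
$$\gamma^{-1}\tilde e_i=a_i^{-t}(a'^{-1}\kappa^{-1}a')\tilde e_i\in a_i^{-t}(\tilde e_i+\varpi L),$$
and $\varpi^{2t}a_i^{-t}L\subset L$. So \eqref{frame} gives $\gamma\in H(F)a_i^ta'\cK$. Hence $\cK'a_i^t\subset H(F)a_i^t\cK'$. The formula follows from the invariance of $\nu$ and of $\cE$.

\emph{Step 2: $\|\phi\|_2\ll q^{dn}$.}
Let $\Omega$ be the image of $U_j$ in $H(\A)\backslash H_i(\A)$, and $|\Omega|$ its volume for a suitably normalized invariant measure. Unfolding gives
$$\phi(x)=|\Omega|^{-1}\,\#\{\gamma\in H(R)\backslash H_i(R):\ \gamma x\in H(\A)U_j\}.$$
The vectors $\gamma^{-1}\tilde w_i$ arising here are distinct unit vectors of a totally definite space over $R$, and they lie in $xU_j\tilde w_i$. Their inner products are integral at all finite places; at $\lambda$ this holds because $\cK'\tilde w_i\subset a'L$. The inner products have absolute value at most $1$ at all real places, so they equal $0$ or $\pm1$. There are therefore at most $2(m+1)$ such vectors.

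To bound $|\Omega|$, put $L':=a'L\cap\sum_lFf_l$. Apply Lemma \ref{witt} in the lattice $a'L$ to the vectors $\tilde e_i$ and $\varpi^{2n_l}\tilde e_l$ ($l\neq i$). It shows that the orbit $\cK'\tilde e_i$ contains all the unit vectors
$$\sqrt{1-(\xi,\xi)}\;\tilde e_i+\xi,\qquad\xi\in\varpi L'.$$
On this set the invariant measure of the sphere is a fixed multiple of $d\xi$.

In the block $\cW_l$, $l\neq i$, the lattice $L'$ is spanned by $\varpi^{2n_l}(x_{l1}^+-x_{l1}^-)$ and the vectors $\varpi^{\pm2n_l}x_{ls}^\pm$ with $s\geq2$. Elsewhere it is the standard lattice. So its volume is $\gg q^{-2(d-1)n}$. At $p$ we lose at most $[J:J_j]=p^{jD}\leq q^{2n}$. Thus $|\Omega|\gg q^{-2dn}$, and $\|\phi\|_2^2\leq\|\phi\|_\infty\ll q^{2dn}$.

\emph{Step 3: mixing.}
By strong approximation, the $H_i(F)$-invariant functions in $L^2(X)$ are constant. By the Howe--Moore theorem, the same holds for the subgroup $\Spin(\cW_i)(F)$, which is split of type $D_r$.

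We use Oh's bound \cite[Theorem 1.1]{Oh02} for this subgroup. In a unitary representation without invariant vectors, the matrix coefficients at a dominant $a$ of unit vectors fixed by a given open subgroup are
$$\ll\prod_\alpha\Xi(\alpha(a)).$$
Here $\alpha$ runs over any strongly orthogonal set of positive roots, and $\Xi$ is the Harish-Chandra function of $\mathrm{PGL}_2(F)$, so that $\Xi(x)\ll|x|^{-1/4}$ for $|x|\geq1$.

Take the $r/2$ roots $\epsilon_1+\epsilon_2,\ \epsilon_3+\epsilon_4,\dots$, which have absolute value $q^{4t}$ on $a_i^t$. The product is then $\ll q^{-rt/2}=q^{-(d+1)t}$. Both $\phi$ and $1_\cE$ are fixed by $\cK\cap\Spin(\cW_i)(F)\subset\cK'$. Steps 1 and 2 now give
$$|\nu_t(\cE)-\vol(\cE)|\ll q^{-(d+1)t}\|\phi\|_2\ll q^{-n}.\qedhere$$
\end{proof}

\subsection{Extrapolation}

\begin{prop}\label{extrap}
Let $P$ be a form with integer coefficients and of degree $k\leq T(n_0)^{1/2}$, whose coefficients have absolute value $e^{O(kn_0)}$. Suppose that $P$ vanishes on the support of $\mu_{n_0}$. Then
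$$\mu_n\{P=0\}\geq1-o(1)\quad\text{for all }n\geq n_0,$$
where $o(1)$ tends to $0$ as $n_0\to\infty$, uniformly in $n$ and $P$.
\end{prop}

\begin{proof}
Let $\bn$ have level $n\geq n_0$ with $n_i=n$, and obtain $\bn^+$ by increasing $n_i$ to $n+1$. We claim that
\begin{equation}\label{step}
\mu_{\bn^+}\{P=0\}\geq\mu_\bn\{P=0\}-O(nT^{-1/2}),\qquad T=T(n).
\end{equation}
It takes $d$ such steps to pass from $\mu_n$ to $\mu_{n+1}$, and $\sum_nnT(n)^{-1/2}$ converges. So the claim implies the proposition.

Use the notation of \S\ref{s:lifts} for this $i$. Let $\cE_1\subset X$ be the union of the $U_0$-orbits on which $\|P\circ y\|_v\leq p^{-T}$. Let $\cE_2$ be the union of the $U_j$-orbits outside $\cE_1$ that contain a zero of $P\circ y$. Lemma \ref{schwarz} gives $\vol(\cE_2)\leq Tp^{-j}\ll T^{-1}$. By \eqref{algpts} and Proposition \ref{equi},
\begin{align*}
\mu_\bn\{P=0\}&\leq\nu_n(\cE_1)+\nu_n(\cE_2)\\
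&\leq\nu_{n+1}(\cE_1)+O(T^{-1})\\
&\leq\mu_{\bn^+}\{\|P\|_v\leq p^{-T}\}+O(T^{-1}).
\end{align*}

Let $y$ be a point of the support of $\mu_{\bn^+}$ with $P(y)\neq0$. By the product formula and Proposition \ref{measures}(ii), the average of the non-negative numbers $-\log\|P(\sigma y)\|_v$ over $\sigma\in\Gal_K$ is $\ll kn$. Since $\mu_{\bn^+}$ is Galois invariant, it follows that
$$\mu_{\bn^+}\{0<\|P\|_v\leq p^{-T}\}\ll kn/T\leq nT^{-1/2}.$$
This proves \eqref{step}.
\end{proof}

Choose a closed subset $Z\subset\cA_{\overline\Q}$ that is minimal subject to
$$c:=\limsup_n\mu_n(Z)>0 .$$
Then $Z$ is irreducible, and $\mu_n(Z')\to0$ for every proper closed subset $Z'\subset Z$. In particular, the Hecke translates of $B$ are Zariski dense in $Z$.

\begin{prop}\label{small}
One has $\dim Z\leq4Dm^2\leq4[R:\Q]m^4$.
\end{prop}

\begin{proof}
Suppose that $\dim Z>4Dm^2$. Take $n_0$ large and $k:=\lfloor T(n_0)^{1/2}\rfloor$. There are $\gg k^{\dim Z}$ monomials of degree $k$ that are linearly independent on $Z$. By Proposition \ref{measures}(ii), this is more than twice the number of $\Gal_\Q$-conjugates of the points in the support of $\mu_{n_0}$.

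Vanishing at these conjugates is a Galois stable system of linear equations, each of logarithmic height $O(kn_0)$. Siegel's lemma \cite{BV83} gives a non-zero integral combination $P$ of the monomials that satisfies them and has coefficients of size $e^{O(kn_0)}$.

The form $P$ does not vanish on $Z$, so $\mu_n(Z\cap\{P=0\})\to0$. Hence $\liminf_n\mu_n\{P=0\}\leq1-c$. For large $n_0$ this contradicts Proposition \ref{extrap}.
\end{proof}

\subsection{The monodromy of $Z$}
Let $Z^\circ$ be the smooth locus of $Z$. For a Hecke translate $y\in Z^\circ$, let $\fh_y$ be the Lie algebra of the geometric $\ell$-adic monodromy group of the universal family over $Z^\circ$, with base point $y$. We view $\fh_y\otimes\C$ inside $\End(\V)$, where $\V:=V_\ell B\otimes\C$, by means of the quasi-isogeny from the fibre at $y$ to $B$.

\begin{lemma}\label{ws}
The Lie algebra $\fh_y\otimes\C$ is semisimple and is normalized by $\fm$. Its simple ideals have dimension at most $(\dim Z+1)^2$.
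\end{lemma}

\begin{proof}
The connected monodromy group is semisimple, and it is normal in the generic Mumford--Tate group of $Z$ \cite{And92}. The latter contains the Mumford--Tate group of the fibre at $y$, which is $\bM$.

By \cite[Theorem 1.3]{RY}, an irreducible subvariety of a Shimura variety of abelian type that meets one Hecke orbit in a Zariski dense set is weakly special. So $Z$ is the image of the Hermitian symmetric domain of its connected monodromy group \cite[\S\S3--4]{Moo98}, and no $\Q$-simple factor of this group is compact.

Each simple ideal is therefore Galois conjugate to the complex Lie algebra of an irreducible Hermitian domain of dimension $\delta\leq\dim Z$. Such an algebra equals $\mathfrak p^+\oplus\mathfrak p^-\oplus[\mathfrak p^+,\mathfrak p^-]$, so it has dimension at most $2\delta+\delta^2$.
\end{proof}

The space $\V$ is a sum of copies of $V\otimes\cC$, one for each embedding of $R$ in $\C$. Let $\V_0:=\eps V\otimes\cC$, inside the copy for the given embedding, and let $\V_1$ be the natural complement. Let $\fb:=\mathfrak{so}(\cW\otimes_F\C)$ act on $\V_0$ through the Clifford algebra, and by zero on $\V_1$.

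\begin{prop}\label{mono}
There is a Hecke translate $y\in Z^\circ$ with $\fb\subset\fh_y\otimes\C$.
\end{prop}

\begin{proof}
Use \S\ref{s:lifts} with $i=1$ and $\bn=(n,\dots,n)$, where $n$ is large and $\mu_n(Z^\circ)\geq c/2$. Put $\bH:=\Res_{R/\Q}H_1$.

\emph{Step 1: many points with a common specialization.}
Let $K'\supset K$ be a number field over which $Z$ is defined. Let $\mathcal O$ be the strict henselization of $O_{K'}$ at $v$, with fraction field $K^{sh}$. Let $\mathcal Z$ be the normalization of the closure of $Z$ in $\cA_{\mathcal O}$. The fibres of $\mathcal Z\to\cA_{\mathcal O}$ have at most $b$ points, for some $b$ independent of $n$. The points $[ha^\bn]$ are prime-to-$p$ isogenous to $B$, so those lying in $Z^\circ$ extend to $\mathcal O$-points of $\mathcal Z$.

By Proposition \ref{equi}, the $U_j$-orbits containing a point $ha_1^n$ with $[ha^\bn]\in Z^\circ$ have total volume at least $c/3$. So they fill a proportion at least $c/3$ of some $U_0$-orbit. All points of this orbit have the same reduction in $\cA$. Keeping a proportion at least $c/3b$, we may assume that the chosen points have the same specialization in $\mathcal Z$.

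Fix one of them, $y=[h_0a^\bn]$. Choose all representatives $h$ with $h_p\in J_j$. Each of the points $y'=[ha^\bn]$ then satisfies
$$ha_1^n\in\gamma\,h_0a_1^n\,\kappa\,U_j\qquad\text{for some }\gamma\in H_1(R),\ \kappa\in J .$$
At $p$ this says $\gamma^{-1}\in\kappa J_j$. So the set $\Gamma_n\subset\bH(\Q)\cap J$ of these $\gamma$ meets a proportion at least $c/3b$ of the cosets of $J_j$. Moreover, $\gamma$ is the isomorphism from the reduction of $y$ to that of $y'$.

\emph{Step 2: commutators are geometric.}
The common specialization gives an \'etale path from $y$ to $y'$ in $\mathcal Z$, which induces $\gamma$ on Tate modules. As $\mathcal Z$ is normal, this path comes from a path in its dense open subscheme $Z^\circ_{K^{sh}}$. The loops given by $\Gal(\overline\Q/K^{sh})$ at $y$ are trivial in $\mathcal Z$. Composing with one of them, we may assume that the path lies in $Z^\circ_{\overline\Q}$.

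Compared along this path, the Galois sections at $y$ and $y'$ differ by elements of the geometric fundamental group. The fibres at $y$ and $y'$ are both isogenous to $B$. So $\gamma^{-1}\sigma\gamma\sigma^{-1}$ lies in the geometric monodromy group for all $\sigma$ in an open subgroup of $\Gal_K$. By Zariski density the same holds for all $\sigma\in\bG_\ell$. Differentiating, we obtain
\begin{equation}\label{comm}
\gamma^{-1}Y\gamma-Y\in\fh_y\qquad(Y\in\mathrm{Lie}(\bG_\ell))
\end{equation}
for all $\gamma\in\Gamma_n$.

\emph{Step 3: \eqref{comm} holds for all $\gamma\in\bH$.}
Condition \eqref{comm} is the vanishing of certain elements of $\mathcal F\otimes\Q_\ell$, where $\mathcal F\subset\Q[\bH]$ is a finite dimensional space independent of $n$. Suppose that one of these elements is non-zero. As $\Gamma_n$ consists of rational points, some non-zero $f_n\in\mathcal F$ vanishes on $\Gamma_n$.

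If this happens for infinitely many $n$, then after scaling, a subsequence of the $f_n$ converges to some $f\neq0$ in $\mathcal F\otimes\Q_p$. Since $\bH$ is connected, the zero set of $f$ in $J$ has measure zero. Any neighbourhood of it eventually contains all cosets of $J_{j(n)}$ that meet the zeros of $f_n$. This contradicts Step 1. So for suitable $n$ we have \eqref{comm} on all of $\bH$, and hence
$$[\mathrm{Lie}(\bH)\otimes\C,\ \fg_\ell]\subset\fh_y\otimes\C .$$

Now $\mathrm{Lie}(\bH)\otimes\C$ is a sum over the embeddings of $R$. It contains the element acting as $\tilde w_1f_l$ on $\V_0$ and as zero on $\V_1$. Its brackets with $\fs$ give the elements $\tilde wf_l$ with $w\in W$ orthogonal to $w_1$. As $\fs$ normalizes $\fh_y\otimes\C$ and $W$ is irreducible, we obtain $\tilde wf_l$ for all $w\in W$ and all $l$. These elements generate $\fb$.
\end{proof}

\subsection{Proof of Theorem \ref{main} for odd $\ell$}\label{s:odd}
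Take $m$ so large that Proposition \ref{overalg} applies with $N=d+m$, and that $(4[R:\Q]m^4+1)^2\leq m^9$. By Proposition \ref{small}, Lemma \ref{ws} and Proposition \ref{mono}, the Lie algebra $\fh:=\fh_y\otimes\C$ satisfies the hypotheses of Proposition \ref{overalg}. Every element of $\fm$ normalizes $\fh$ and preserves $\V_0$ and $\V_1$.

Let $Y\in\fm$. The products $e_I$ of an even number of distinct $e_i$ form a basis of $\End(S)$. So on $\eps V=S\otimes E$ we can write
$$Y=\sum_{|I|\text{ even}}e_I\otimes Y_I,\qquad Y_I\in\End(E).$$
On $\V_0$, the element $e_I$ acts as $\pm\prod_{i\in I}\tilde e_i\in\Lambda^{|I|}$, and $Y_I$ acts as an element of $\cD$. Proposition \ref{overalg}(i) shows that $Y_I=0$ for $|I|\geq4$, and that $Y_I\in\cB$ for $|I|=2$.

The ideal of $\fg_\ell$ complementary to $\fs$ acts through $\End(E)\subset\cD$. By Proposition \ref{overalg}(ii), it commutes with the $Y_I$ for $|I|=2$.

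Let $V'=S\otimes E'$ be a constituent on which $\fs$ acts non-trivially. It is stable under $Y$, so $E'$ is stable under every $Y_I$. By Schur's lemma, the $Y_I$ with $|I|=2$ are scalars on $E'$. The corresponding $e_I$ span $\fs$. Therefore $Y|_{V'}\in\fs+\End(E')$, and $Y$ normalizes the image of $\fs$ in $\End(V')$.\qed

\section{$\ell$-independence of algebraic monodromy groups}

\subsection{A common maximal torus}\label{s:torus}
Let $\ell,\ell'$ be any two primes, and enlarge $K$ so that both monodromy groups are connected. For a set of places of density one, Frobenius generates a Zariski dense subgroup of a maximal torus in each of $\bG_\ell$ and $\bG_{\ell'}$ \cite{Ser81}. At a place of good reduction not above $2\ell\ell'$, the two Frobenius elements are conjugate in $\bM(\C)$ \cite[Theorem 1.1]{KZ}.

After conjugation by $\bM(\C)$ we may therefore assume that $\bG_{\ell,\C}$ and $\bG_{\ell',\C}$ share a maximal torus. This is Theorem \ref{indep}(i).

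The two groups have the same constituents, with the same weights. By (C) and Lemma \ref{edges}, they have the same set $\Phi^{sh}$ of short roots. The short roots of $B_n$ form $n$ copies of $A_1$. Those of any other classical simple algebra form an irreducible system of rank at least two. So the short roots belonging to factors of type $B$ are the same for $\ell$ and $\ell'$: they are the $A_1$-components of $\Phi^{sh}$.

\subsection{Proof of Theorem \ref{main}}\label{s:all}
Let $\ell'$ be arbitrary, take $\ell$ odd, and use \S\ref{s:torus}. Let $V'$ be a constituent and $\mathfrak a$ the sum of the simple ideals of type $B$ in $\fg'_\ell$. By \S\ref{s:odd}, $\mathfrak a$ is an ideal of $\fm'$.

The common Cartan subalgebra contains a Cartan subalgebra of $\mathfrak a$, and the latter commutes with the complementary ideal of $\fm'$. So for each short root $\alpha$ of $\mathfrak a$, the $\alpha$-weight space of $\fm'$ is the line $\mathfrak a_\alpha$. Since $\alpha$ is also a root of $\fg'_{\ell'}$, this line lies in $\fg'_{\ell'}$. The short root spaces generate $\mathfrak a$, so $\mathfrak a\subset\fg'_{\ell'}$.

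Thus $\mathfrak a$ is an ideal of $\fg'_{\ell'}$. By \S\ref{s:torus} it is the sum of all the simple ideals of type $B$. This proves the theorem for $\ell'$.\qed

\subsection{Proof of Theorem \ref{MT}}
On each constituent, the derived algebra of $\fg'_\ell$ is irreducible, and it is an ideal of $\fm'$ by Theorem \ref{main}. Its centralizer consists of scalars, so it is the derived algebra of $\fm'$. Hence all simple factors of $\fm$ are of type $B$, and (D) applies.\qed

\subsection{Proof of Theorem \ref{indep}}
By Theorem \ref{main}, the argument of \S\ref{s:all} applies to any two primes. It shows that the factors of type $B$ have the same roots for $\ell$ and $\ell'$.

Let $\Psi$ be a component of $\Phi^{sh}$ of rank at least two. The simple factor containing it has root system $\Psi$, or else $\Psi=D_n$ and the factor is $C_n$ with $n\geq3$. In the second case the factor acts through its standard representation. Its long roots are then the non-zero differences of weights of a constituent that lie in the span of $\Psi$ but not in $\Psi$. This description does not involve $\ell$, and (ii) follows.

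If $C_n$ is replaced by $D_n$, then both factors are ambiguous, because they have the same weights on $V$. So if $\fg_\ell$ has no ambiguous factor, the root systems agree for every $\ell'$. The coroots then agree as well, since they are determined by the roots and the trace form of $V$. Hence there is an isomorphism $\bG_{\ell,\C}\simeq\bG_{\ell',\C}$ that is the identity on the common torus. It matches two representations with the same character, so it is conjugation by an element of $\GL(V)$.\qed

\subsection{Proof of Corollary \ref{EndZ}}
By \cite[Theorem 5.13]{Pin98}, there is a prime $\ell$ for which $(\bG_\ell,V_\ell A)$ is the base change of a pair over $\Q$ with $\Q$-simple derived group. So $V$ is a tensor product of $k$ Galois conjugate minuscule representations of simple factors. As $V$ is symplectic, each of them is symplectic and $k$ is odd.

If the factors are of type $B$, Theorem \ref{MT} applies. Otherwise their representations have even dimension at least $6$, and the hypothesis on $g$ forces $k=1$. Three cases remain.
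\begin{enumerate}[(a)]
\item $V$ is the standard representation of $C_g$. Then $\bG_\ell=\GSp_{2g}$, and the Mumford--Tate conjecture holds by (A).
\item $V$ is a half-spin representation of $D_{4j+2}$ with $j\geq1$. Then $2g=2^{4j+1}$.
\item $V$ is the middle exterior power for $A_{2j-1}$ with $j\geq3$ odd. Then $2g=\binom{2j}{j}$.
\end{enumerate}
In (b) and (c) there is no ambiguous factor, so Theorem \ref{indep} gives (i). The hypothesis of (ii) excludes these two cases.\qed

\begin{thebibliography}{DDMS99}
\bibitem[And92]{And92} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).
\bibitem[Bog80]{Bog80} F. Bogomolov, \emph{Sur l'alg\'ebricit\'e des repr\'esentations $\ell$-adiques}, C. R. Acad. Sci. Paris 290 (1980).
\bibitem[BV83]{BV83} E. Bombieri, J. Vaaler, \emph{On Siegel's lemma}, Invent. Math. 73 (1983).
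\bibitem[Del82]{Del82} P. Deligne, \emph{Hodge cycles on abelian varieties}, in Lecture Notes in Math. 900, Springer, 1982.
\bibitem[DDMS99]{DDMS99} J. Dixon, M. du Sautoy, A. Mann, D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.
\bibitem[DKSS13]{DKSS13} Z. Dvir, S. Kopparty, S. Saraf, M. Sudan, \emph{Extensions to the method of multiplicities, with applications to Kakeya sets and mergers}, SIAM J. Comput. 42 (2013).
\bibitem[EM93]{EM93} A. Eskin, C. McMullen, \emph{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. 71 (1993).
\bibitem[Fal83]{Fal83} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).
\bibitem[HL25]{HL25} C.-Y. Hui, W. Lee, \emph{Rectangular representations and $\lambda$-independence of algebraic monodromy groups}, arXiv preprint, 2025.
\bibitem[Jia25]{Jia25} R. Jiang, \emph{$p$-adic monodromy and mod $p$ unlikely intersections, II}, arXiv:2512.00687.
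\bibitem[Kat81]{Kat81} N. Katz, \emph{Serre--Tate local moduli}, in Lecture Notes in Math. 868, Springer, 1981.
\bibitem[KZ]{KZ} M. Kisin, R. Zhou, \emph{Independence of $\ell$ for Frobenius conjugacy classes attached to abelian varieties}, arXiv:2103.09945.
\bibitem[LP90]{LP90} M. Larsen, R. Pink, \emph{Determining representations from invariant dimensions}, Invent. Math. 102 (1990).
\bibitem[LP95]{LP95} M. Larsen, R. Pink, \emph{Abelian varieties, $\ell$-adic representations, and $\ell$-independence}, Math. Ann. 302 (1995).
\bibitem[MP16]{MP16} K. Madapusi Pera, \emph{Integral canonical models for spin Shimura varieties}, Compos. Math. 152 (2016).
\bibitem[Moo98]{Moo98} B. Moonen, \emph{Linearity properties of Shimura varieties, I}, J. Algebraic Geom. 7 (1998).
\bibitem[Mum69]{Mum69} D. Mumford, \emph{A note of Shimura's paper ``Discontinuous groups and abelian varieties''}, Math. Ann. 181 (1969).
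\bibitem[Noo00]{Noo00} R. Noot, \emph{Abelian varieties with $\ell$-adic Galois representation of Mumford's type}, J. Reine Angew. Math. 519 (2000).
\bibitem[Oes82]{Oes82} J. Oesterl\'e, \emph{R\'eduction modulo $p^n$ des sous-ensembles analytiques ferm\'es de $\Z_p^N$}, Invent. Math. 66 (1982).
\bibitem[Oh02]{Oh02} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).
\bibitem[Pin98]{Pin98} R. Pink, \emph{$\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture}, J. Reine Angew. Math. 495 (1998).
\bibitem[Poo14]{Poo14} B. Poonen, \emph{$p$-adic interpolation of iterates}, Bull. Lond. Math. Soc. 46 (2014).
\bibitem[RY]{RY} R. Richard, A. Yafaev, \emph{Generalised Andr\'e--Pink--Zannier conjecture for Shimura varieties of abelian type}, Publ. Math. IH\'ES (2025); arXiv:2111.11216.
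\bibitem[Ser66]{Ser66} J.-P. Serre, \emph{D\'ependance d'exponentielles $p$-adiques}, S\'eminaire Delange--Pisot--Poitou 7 (1965/66).
\bibitem[Ser81]{Ser81} J.-P. Serre, \emph{Lettres \`a Ken Ribet du 1/1/1981 et du 29/1/1981}, \OE uvres IV, no. 133.
\bibitem[Vas08]{Vas08} A. Vasiu, \emph{Some cases of the Mumford--Tate conjecture and Shimura varieties}, Indiana Univ. Math. J. 57 (2008).
\end{thebibliography}

\end{document}
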